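\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\def\rit{\mathbb R}
\def\eps{\varepsilon}
\def\beq{\begin{equation}}
\def\eeq{\end{equation}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\centerline{\Large \bf Inviscid damping and vorticity depletion for shear layers}

\bigskip

\centerline{\Large \bf with stationary points of any finite order}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\subsubsection*{Abstract}

We prove pointwise decay estimates for the Euler equations linearized at a shear layer $U(y)$ whose stationary points have arbitrary finite orders, in the half plane, the plane, a channel or a torus. Near an interior point of order $m\ge3$, the stream function generically decays like $t^{-2/m}$ and the vorticity is not depleted. Away from this point the rate is $t^{-1-1/m}$ for odd $m$ and $t^{-1-2/m}$ for even $m$. If the initial vorticity vanishes at the point as fast as $U''$, which is automatic for $m=2$, the vorticity is depleted to order $m$. These rates are optimal and contain no logarithm, and the spectral assumption under which they are proved is necessary.

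\section{Introduction}

We study the long time behavior of the solutions of
\beq\label{euler}
\partial_t v+U\partial_xv+(U'v_2,0)+\nabla p=0,\qquad \nabla\cdot v=0,
\eeq
for $y\in I$, with $v_2=0$ on $\partial I$. The main case is the half plane $I=[0,\infty)$, but $I$ may also be $\rit$, a compact interval or a circle. A zero $p$ of $U'$ is called a \emph{stationary point}. It has \emph{order} $m\ge2$ if $U(y)-U(p)\sim b(y-p)^m$ with $b\ne0$.

For monotone flows in a channel, the stream function decays like $t^{-2}$ and the horizontal velocity like $t^{-1}$ \cite{WZZ18,Jia}. F. Bouchet and H. Morita \cite{BM} predicted the same rates in the presence of stationary points of order $2$, because the limiting vorticity profile $\omega^\infty$ vanishes at these points. This ``vorticity depletion'' was proved by D. Wei, Z. Zhang and W. Zhao \cite{WZZ19}. A. Ionescu, S. Iyer and H. Jia \cite{IIJ} obtained $|\omega^\infty|\lesssim|y-p|^{7/4}$ without symmetry assumption.

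D. Bian and E. Grenier \cite{BG} considered the half plane, with finitely many points of order $2$ having distinct velocities, and allowed unstable and simple embedded eigenvalues. Their main theorem bounds the stream function by $t^{-1}|\log|y-p||$ and $\omega^\infty$ by $|y-p|^2|\log|y-p||$. On the torus, the bounds $t^{-2}$ and $|y-p|^2$ were then obtained by Q. Chen, H. Jia, D. Wei and Z. Zhang \cite{CJWZ} for the Kolmogorov flow, and by R. Beekie, S. Chen and H. Jia \cite{BCJ} for spectrally stable flows with two points of order $2$.

All these results require $U''(p)\ne0$. For $m\ge3$, the solutions of Rayleigh equation are described in \cite{BG2}, but we know of no decay rate for (\ref{euler}).

\medskip

This paper treats all finite orders. The stationary points may share the same velocity and may lie on the wall. For a spectrally stable flow with one interior stationary point, and a smooth compactly supported initial vorticity $\omega_0$, we find the following optimal rates for the stream function $\psi$.
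$$
\begin{array}{l|cccc}
 & \|\psi\|_{L^\infty} & \|\partial_y\psi\|_{L^\infty} & \psi\hbox{ away from }p & \omega^\infty\hbox{ near }p\\ \hline
m\ge3\hbox{ odd} & t^{-2/m} & t^{-1/m} & t^{-1-1/m} & 1\\
m\ge4\hbox{ even} & t^{-2/m} & t^{-1/m} & t^{-1-2/m} & 1\\
\omega_0=O(|y-p|^{m-2}) & t^{-1-2/m} & t^{-1} & t^{-2} & |y-p|^m
\end{array}
$$
For $m=2$ the last line applies to all data. It shows that the rate $t^{-2}$ persists in the half plane, in spite of the wall, and that the logarithms of \cite{BG} can be removed there too.

\medskip

The proof bounds three derivatives of the resolvent with respect to the phase velocity $c$ and integrates on a line at distance $O(1/t)$ from the real axis. Several ingredients come from earlier work. The derivative $\partial_c+\partial_y/U'$ is that of \cite{WZZ18}. The use of the sign of $U''/(U-c)$ near a stationary point, and the compactness argument, follow \cite{WZZ19,IIJ}. Proposition \ref{green} is a global form of the localization property of \cite{BG,BG2} and of the Green function bounds of \cite{IIJ}. The removal of the logarithm for $m=2$ by an explicit local solution is an idea of \cite{BCJ}. Here explicit solutions also produce the gain at points of even order.

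\subsubsection*{Notation}

We write $f\lesssim g$ if $|f|\le Cg$, and $f\approx g$ if moreover $g\le C|f|$. Primes denote derivatives in the space variable. The horizontal wavenumber is $\alpha>0$ (negative values follow by conjugation), and $\tau=\alpha t$.

\section{Setup and main results}

\noindent Assumption (A1): {\it $U\in C^\infty(I)$. At each infinite end $\pm\infty$ of $I$, for large $|y|$ we have $U'\ne0$ and $|U^{(k)}|\le C_k|U'|$ for all $k\ge1$, and $U''/U'\to\mp\beta$ for some $\beta>0$.}

\medskip

\noindent Assumption (A2): {\it Every stationary point has finite order.}

\medskip

The profiles $1-e^{-y}$ and $ye^{-y}$ satisfy these assumptions, as does any nonconstant analytic profile on a compact interval or a circle. At an infinite end $p$, $U$ has a limit $U(p)$, and $U'/(U-U(p))\to\mp\beta$. The stationary points and the infinite ends, which are finite in number, are called \emph{special points}. We set $\nu_p=1/m$ at a point of order $m$ and $\nu_p=0$ at an end.

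After a Fourier transform in $x$, equation (\ref{euler}) reads
\beq\label{vort}
\partial_\tau\omega+iU\omega=iU''\psi,\qquad\omega=\psi''-\alpha^2\psi,\qquad\psi\in H^1_0(I).
\eeq
For large $\Im c$, the function $\Phi(y,c)=i\int_0^\infty e^{ic\tau}\psi(\tau,y)\,d\tau$ solves Rayleigh equation
\beq\label{ray}
Ray(\Phi):=(U-c)P_c\Phi=\omega_0,\qquad P_c=\partial_y^2-\alpha^2-V,\qquad V=\frac{U''}{U-c}.
\eeq
For $\Im c>0$, $P_c:H^1_0\to H^{-1}$ is Fredholm of index $0$, and it is invertible for large $|c|$. Hence $\Phi$ is meromorphic in the upper half plane.

A real number $c_0$ is called an \emph{embedded eigenvalue} if there is a nonzero $\phi\in H^1_0(I)$ which vanishes at the stationary points of velocity $c_0$ and, away from these points, solves
\beq\label{emb}
\phi''-\alpha^2\phi=\frac{U''\phi}{U-c_0-i0}
\eeq
in the sense of distributions. This includes the generalized embedded eigenvalues of \cite{WZZ19,IIJ}.

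\medskip

\noindent Assumption (A3): {\it There is no embedded eigenvalue.}

\medskip

We fix $\alpha_1>0$ and a closed set $\mathcal A\subset[\alpha_1,\infty)$ of wavenumbers for which (A3) holds. It may be a single point.

\begin{proposition}\label{strip}
Under (A1) and (A2), there is $b_0>0$ such that $P_c$ is invertible for $\alpha\in\mathcal A$ and $0<\Im c\le b_0$.
\end{proposition}

Thus $\Phi$ has finitely many poles. We let $\psi^{modes}=-\sum{\rm Res}\,(e^{-ic\tau}\Phi)$ be the sum of the unstable modes and $\psi^{decay}=\psi-\psi^{modes}$. The corresponding vorticities are $\omega^{modes}$ and $\omega^{decay}$.

We assume that $\omega_0\in C^r(I)$, where $r\ge4$ is at least the largest order of a stationary point. For each stationary point $p$ of order $m$, we choose an integer $0\le j\le m-2$ such that $\omega_0=O(|y-p|^j)$. The choice $j=0$ is always allowed. To each special point we attach two exponents.
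\begin{itemize}
\item[(a)] If $p$ is interior and $j=m-2$, then $\gamma_p=1+2/m$ and $\theta_p=1+1/m$.
\item[(b)] If $p$ is interior, $j<m-2$, and $m$ and $j$ are even, then $\gamma_p=\theta_p=(j+2)/m$.
\item[(c)] At any other stationary point, $\gamma_p=(j+2)/m$ and $\theta_p=(j+1)/m$.
\item[(d)] At an end, we assume $\partial_y^k\omega_0=O(|U'|^{\gamma_p})$ for $k\le4$ and some $\gamma_p\in(0,2]$, and we set $\theta_p=\gamma_p$.
\end{itemize}
Let $\|\omega_0\|$ be the sum of the $C^r$ norm and of the constants in (d), and let
$$
\sigma=\min\Bigl(1,\min_p\theta_p\Bigr),\qquad d_p=|U(y)-U(p)|+\tau^{-1}.
$$
Near a stationary point, $d_p\approx(|y-p|+\tau^{-1/m})^m$.

\begin{theorem}\label{main} (Asymptotic behavior) \\
Assume (A1) and (A2), and let $\alpha\in\mathcal A$ and $\tau\ge1$. There is a function $\omega^\infty$ such that, in a fixed neighbourhood of each special point $p$,
\begin{align}
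|\psi^{decay}|&\lesssim\tau^{-2}d_p^{\gamma_p-2}+\tau^{-1-\theta_p}d_p^{\nu_p-1}+\tau^{-1-\sigma},\label{m1}\\
|\partial_y\psi^{decay}|&\lesssim\tau^{-1}d_p^{\gamma_p-1-\nu_p}+\tau^{-1-\sigma},\label{m2}\\
|\omega^\infty|&\lesssim|U-U(p)|^{\gamma_p-2\nu_p}.\label{m3}
\end{align}
Outside these neighbourhoods, the three bounds are $\tau^{-1-\sigma}$, $\tau^{-1}$ and $1$. Moreover,
\beq\label{m4}
\omega=\omega^{modes}+\omega^\infty e^{-iU\tau}+\omega^{remain},\qquad|\omega^{remain}|\lesssim\tau^{-\sigma},
\eeq
except that near a point of type (b) or (c) one must add $\tau^{-1}|y-p|^{j-m}+\tau^{-\theta_p}|y-p|^{-1}$ to the last bound. All the constants are at most $C(1+\alpha)^{N_0}\|\omega_0\|$, where $N_0$ is absolute and $C$ depends only on $U$, $\mathcal A$ and the exponents.
\end{theorem}

\noindent{\it Remarks.} If all stationary points are interior and of order $2$, and $\gamma_p=2$ at the ends, then uniformly in $y$,
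$$
|\psi^{decay}|\lesssim\tau^{-2},\quad|\partial_y\psi^{decay}|\lesssim\tau^{-1},\quad|\omega^{remain}|\lesssim\tau^{-1},\quad|\omega^\infty|\lesssim|y-p|^2.
$$
For bounded $y$, $\gamma_p\ge1$ at the ends is enough.

The proof shows that (A3) is not needed for large $\alpha$. As the constants grow polynomially, the estimates can be summed over $\alpha$ for smooth data which are periodic in $x$. For $U=y^m$ on $[-1,1]$, the argument of Lemma \ref{model} gives (A3), and the absence of unstable modes, for every $\alpha$.

\begin{theorem}\label{sharp} (Optimality) \\
Assume (A1) and (A2) and fix $\alpha$. In (i)--(iii), assume also (A3) and that there is no unstable mode, let $p$ be an interior point of order $m$, and let $a\ne0$.

(i) If $\omega_0\sim a(y-p)^j$ with $j\le m-3$, then on a neighbourhood of $p$, for large $\tau$,
$$
\|\psi\|_{L^\infty}\approx\tau^{-(j+2)/m},\quad\|\psi'\|_{L^\infty}\approx\tau^{-(j+1)/m},\quad\|\psi'\|_{L^2}\approx\tau^{-(j+3/2)/m}.
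$$

(ii) If moreover $m$ or $j$ is odd and $\sigma=\theta_p$, then for every small $\rho>0$,
$$
\limsup_{\tau\to\infty}\tau^{1+\sigma}\|\psi\|_{L^\infty([p+\rho,p+2\rho])}>0.
$$

(iii) If $\omega_0\sim a(y-p)^m$, then $\sup_{|y-p|\le\rho}|\omega^\infty|\approx\rho^m$ for small $\rho$, and $\|\psi\|_{L^\infty}$ is not $o(\tau^{-1-2/m})$. On some compact interval free of stationary points, $\|\psi\|_{L^\infty}\gtrsim\tau^{-2}$ and $\|\psi'\|_{L^\infty}\gtrsim\tau^{-1}$ for large $\tau$.

(iv) If (A3) fails, there is $\omega_0\in C_c^\infty$ for which $\psi$ is not the sum of finitely many unstable modes and of a function in $L^1(\rit^+;L^\infty(I))$.
\end{theorem}

The exponent $\theta_p$ of type (b) is optimal too, by (ii) applied to data vanishing to order $j+1$.

Embedded eigenvalues can be allowed if their modes are subtracted (see \cite{RZ,LRWZ} for monotone flows). On the half line, let $\phi_-$ be a decaying solution of $P_c\phi_-=0$. The \emph{order} of an embedded eigenvalue is its order as a zero of $\phi_-(0,c)/\phi_-'(0,c)$.

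\begin{theorem}\label{embedded} (Embedded eigenvalues) \\
Let $I=[0,\infty)$ and fix $\alpha$. Assume (A1) and (A2), and let $\omega_0$ be smooth, with (d) valid for all $k$. Suppose that there are finitely many embedded eigenvalues $c_l$, of finite orders $n_l$, all different from $U(0)$ and from the velocities of the special points. After adding to $\psi^{modes}$ terms $\tau^ne^{-ic_l\tau}\phi_{l,n}(y)$ with $n<n_l$, the estimates (\ref{m1})--(\ref{m4}) hold outside any neighbourhood of the layers $\{U=c_l\}$.

If $n_l=1$, then $|\psi^{decay}|\lesssim\tau^{-1}$ near $\{U=c_l\}$. If moreover the eigenfunction is in $H^2$, all the estimates hold near $\{U=c_l\}$ as well.
\end{theorem}

An eigenfunction which is not in $H^2$ has an unbounded derivative, so that in general $\partial_y\psi^{decay}$ is then unbounded.

Compared with \cite{BG}, we use four derivatives of $\omega_0$ instead of two, and a definite exponential rate for $U$. Their requirement that extremal velocities are not embedded eigenvalues is understood here in the sense of (\ref{emb}). We do not claim optimality for the power of $\alpha$, for the exponents at ends and at boundary stationary points, or for the bound on $\omega^{remain}$.

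\medskip

Section 3 contains the estimates on Rayleigh equation. Theorem \ref{main} is proved in Sections 4 and 5, Theorem \ref{sharp} in Section 6 and Theorem \ref{embedded} in Section 7.

\section{Study of Rayleigh equation}

In this section $c$ is close to a fixed real number $c_0$. Subtracting $c_0$ from $U$ and $c$, we assume $c_0=0$, $\Im c>0$ and $\eps:=|c|\le\eps_0$. We write $P=P_c$.

\subsection{Local scales}

Let $\mathcal S$ be the set, possibly empty, of special points with $U(p)=0$. For $p\in\mathcal S$, let $N_p$ be the component of $\{|U|\le\delta\}$ which reaches $p$. Let $\mathcal R$ be the complement of the $N_p$. We first choose $\delta$ small and a constant $K$ large. We then choose $\eps_0$ small, in particular smaller than the distance from $0$ to the other velocities of special points. Set
$$
\mu=|U|+\eps,\quad\nu=\nu_p\quad\hbox{on }N_p,\qquad\mu=1,\quad\nu=0\quad\hbox{on }\mathcal R,
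$$
and $\ell=\mu^\nu$, $q=\mu/|U-c|$. By (A1) and (A2),
\beq\label{scales}
|U-c|+\ell|U'|\approx\mu,\qquad|U^{(k)}|\lesssim\mu\ell^{-k}\quad(k\ge1).
\eeq
In particular $q\gtrsim1$. For a small fixed $r_0$, the functions $\mu$ and $\ell$ vary by bounded factors on $B_y=\{z\in I:|z-y|\le r_0\ell(y)\}$ and on its double.

On $B_y$ we use the rescaled variable $(z-y)/\ell(y)$. In this variable, $\|g\|_y$ denotes the $H^1$ norm of $g$, and $\|g\|_y^*$ denotes $\ell(y)^2$ times its $H^{-1}$ norm. We also set
$$
\|\phi\|_E^2=\int_I|\phi'|^2+\ell^{-2}|\phi|^2,\qquad\|\phi\|_{E,\alpha}^2=\|\phi\|_E^2+\alpha^2\|\phi\|_{L^2}^2,
$$
and we let $E^*$ be the dual of $(H^1_0,\|\cdot\|_E)$. By Sobolev's inequality,
\beq\label{sob}
\ell^{-1/2}\|\phi\|_y\lesssim\|\phi\|_E,\qquad\ell^{-1/2}|\phi|\lesssim(1+\alpha\ell)^{-1/2}\|\phi\|_{E,\alpha}.
\eeq

In the rescaled variable, $u=(U-c)/\mu(y)$ is bounded in every $C^k$, $\Im u<0$ and $|u|+|u'|\gtrsim1$. Hence $\log u$ is bounded in $L^4$. For $g\in H^1$,
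\beq\label{log}
\frac gu=(g_*\log u)'-g_*'\log u+\frac{g\bar u}{|u|^2+u'^2},\qquad g_*=\frac{gu'}{|u|^2+u'^2}.
\eeq
This identity has three consequences. First,
\beq\label{L1}
\|g/(U-c)\|_y^*\lesssim\ell^2\mu^{-1}\|g\|_y.
\eeq
Second, $g/u$ has a primitive bounded by $C\|g\|_{H^1}\log(2+q)$. Third, if $u_n\to u$ in $C^2$ and $g_n\to g$ weakly in $H^1$, then $g_n/u_n\to g/(u-i0)$ in the sense of distributions.

\subsection{The model problem at a special point}

\begin{lemma}\label{model}
Let $W=bx^m$ with $m\ge2$, on $\rit$ or on a half line ending at $0$, and $\ell=1+|x|$. Alternatively, let $W=\pm e^{-\beta x}$ on $\rit$ and $\ell=1$. Let $a\ge0$, $|\zeta|=1$ and $\Im\zeta\ge0$. If $\|\phi\|_E<\infty$, $\phi(0)=0$ in the case of a half line, and
$$
\phi''=a^2\phi+\frac{W''\phi}{W-\zeta-i0},
$$
then $\phi=0$.
\end{lemma}

\begin{proof}
Multiplying by $\bar\phi$, with a cutoff at infinity, gives
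\beq\label{quad}
\int|\phi'|^2+a^2|\phi|^2+\frac{W''|\phi|^2}{W-\zeta-i0}=0.
\eeq
In all cases $WW''\ge0$. If $\Im\zeta>0$, the imaginary part gives $\int W''|\phi|^2|W-\zeta|^{-2}=0$. The real part is then
$$
\int|\phi'|^2+a^2|\phi|^2+WW''|\phi|^2|W-\zeta|^{-2}=0,
$$
so $\phi=0$.

If $\zeta=\pm1$, the imaginary part gives $\sum_{W=\zeta}W''|\phi|^2/|W'|=0$. At all these points $W''$ has the sign of $\zeta$, so $\phi$ vanishes there. By Hardy's inequality, $\phi\in H^2_{loc}\subset C^1$. An integration by parts turns (\ref{quad}) into
$$
\int\Bigl|\phi'-\frac{W'\phi}{W-\zeta}\Bigr|^2+a^2|\phi|^2=0.
$$
The boundary terms vanish at the zeros of $W-\zeta$, and along a sequence going to infinity. Thus $\phi=C(W-\zeta)$, with a single constant $C$ since $\phi\in C^1$. Finally $\|\phi\|_E<\infty$ forces $C=0$.
\end{proof}

\subsection{Energy estimate}

\begin{proposition}\label{energy}
There is a compact set $\mathcal K\subset I\setminus\mathcal S$ such that, for $\eps\le\eps_0$, $\alpha\ge\alpha_1$ and $\phi\in H^1_0$,
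\beq\label{en}
\|\phi\|_{E,\alpha}\lesssim\|P\phi\|_{E^*}+\|\phi\|_{L^\infty(\mathcal K)}.
\eeq
The last term can be dropped if $\alpha$ is large or if $\alpha\in\mathcal A$. The constants do not depend on $\alpha$.
\end{proposition}

\begin{proof}
The \emph{neck} of $p\in\mathcal S$ is $N_p\cap\{|U|\ge K\eps\}$. On the neck of a stationary point, with $\rho=|y-p|$,
\beq\label{Vneck}
V=\frac{m(m-1)}{\rho^2}\bigl(1+O(\rho+\eps\rho^{-m})\bigr).
\eeq
On the neck of an end, $V$ is as close to $\beta^2$ as we wish. The \emph{tail} of an end $p$ is $N_p\cap\{|U|\le\eps/K\}$ if $p\in\mathcal S$, and the part where $|y|\ge K$ otherwise. There $|V|\le\alpha_1^2/2$. Hence $\alpha^2+\Re V\gtrsim\alpha^2+\ell^{-2}$ on necks and tails.

The rest of $I$ is covered by boundedly many intervals $B_{y_i}$. Each lies either in a fixed compact set $\mathcal K\subset I\setminus\mathcal S$, or in a \emph{core}. By this we mean a part of $N_p$ where $|U|\lesssim\eps$, with $|U|\approx\eps$ if $p$ is an end.

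Take the real part of $\int\bar\phi P\phi$, and use a partition of unity subordinate to these intervals. By (\ref{log}) applied to a smooth multiple of $|\phi|^2$, the contribution of $V$ on $B_{y_i}$ is at most $C\|\phi\|_E\sup_{B_{y_i}}\ell^{-1/2}|\phi|$. Therefore
\beq\label{garding}
\|\phi\|_{E,\alpha}\lesssim\|P\phi\|_{E^*}+\max_i\sup_{B_{y_i}}\ell^{-1/2}|\phi|.
\eeq

Consider sequences with $c_n\to0$, $\|\phi_n\|_{E,\alpha_n}=1$ and $\|P\phi_n\|_{E^*}\to0$. By (\ref{garding}), $\ell^{-1/2}|\phi_n|\gtrsim1$ at a point $z_n$ of $\mathcal K$ or of a core. By (\ref{sob}), $\alpha_n\ell(z_n)$ is bounded.

Suppose that $z_n$ is in the core of $p$ along a subsequence. Put $\ell_n=\eps_n^{\nu_p}$. Let $p_n=p$ if $p$ is stationary, and define $p_n\in N_p$ by $|U(p_n)|=\eps_n$ otherwise. Then $U(p_n+\ell_nx)/\eps_n$ converges in $C^2_{loc}$ to one of the functions $W$ of Lemma \ref{model}, up to a reflection. After extraction, $\ell_n^{-1/2}\phi_n(p_n+\ell_nx)$ converges weakly in $H^1_{loc}$ to a nonzero solution of the model problem, with $\zeta=\lim c_n/\eps_n$ and $a=\lim\alpha_n\ell_n$. This is impossible.

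Hence $z_n\in\mathcal K$, which proves (\ref{en}). For large $\alpha$ the last term of (\ref{en}) is absorbed thanks to (\ref{sob}). If $\alpha_n\in\mathcal A$, a subsequence converges in $\mathcal A$, and $\phi_n$ converges weakly in $H^1_0$ to a nonzero solution of (\ref{emb}). By (\ref{sob}), it vanishes at the stationary points of $\mathcal S$. This contradicts (A3).
\end{proof}

\noindent{\bf Proof of Proposition \ref{strip}.} The operator $P_c$ is invertible for $|c|\ge R$, with $R$ depending only on $U$ and $\alpha_1$. We cover $[-R,R]$ by finitely many intervals $|c-c_0|<\eps_0(c_0)/2$ and take $b_0=\min\eps_0(c_0)/2$. \qed

\subsection{Localization}

From now on $\alpha\in\mathcal A$. For a small $\eta>0$, let $\Theta(y,z)=e^{-\eta|y-z|}+e^{-\eta|z|}$ and
$$
\Gamma(y,z)=\Theta(y,z)\times\begin{cases}
\min\Bigl\{\dfrac{\mu(y)}{\mu(z)},\Bigl(\dfrac{\mu(z)}{\mu(y)}\Bigr)^{1-\nu_p}\Bigr\}&\hbox{if }y,z\hbox{ lie in the same }N_p,\\[2mm]
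\mu(y)\,\mu(z)^{1-\nu(z)}&\hbox{otherwise.}
\end{cases}
$$

\begin{proposition}\label{green}
Let $v>0$ vary by a bounded factor on each $B_z$. If $f\in H^{-1}(I)$ and $\|f\|_z^*\le v(z)$ for all $z$, then, uniformly in $\alpha$,
$$
\|P^{-1}f\|_y\lesssim\mathcal Gv(y):=\int_I\Gamma(y,z)\,v(z)\,\frac{dz}{\ell(z)}.
$$
\end{proposition}

\begin{proof}
By a partition of unity, it suffices to take $f$ supported in $B_z$ with $\|f\|_{E^*}\le1$, and to show that $\phi=P^{-1}f$ satisfies $\|\phi\|_y\lesssim\ell(z)^{1/2}\Gamma(y,z)$. Let $n=\ell^{-1/2}|\phi|$.

\medskip

\noindent{\it Step 1: Two consequences of the energy estimate.}
Conjugate $P$ by the weight $\exp(\eta_0\min\{{\rm dist}(\cdot,B_z),L\})$. This changes $P$ by $O(\eta_0)$ as an operator from $E$ to $E^*$. Fixing $\eta_0$ small and letting $L\to\infty$, we get
\beq\label{base}
\ell(y)^{-1/2}\|\phi\|_y\lesssim e^{-\eta_0|y-z|}.
\eeq
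Next, let $\xi$ be a cutoff with $\xi f=0$ and $|\xi^{(k)}|\lesssim\ell^{-k}$, such that ${\rm supp}\,\xi'$ is covered by boundedly many $B_y$. Since $P(\xi\phi)=2(\xi'\phi)'-\xi''\phi$,
\beq\label{cut}
\|\xi\phi\|_E\lesssim\sup_{{\rm supp}\,\xi'}n.
\eeq
If the double of $B_y$ meets $B_z$, then (\ref{base}) gives the result. Otherwise (\ref{cut}) bounds $\|\phi\|_y$ by the values of $|\phi|$ on this double. It is thus enough to estimate $n$.

\medskip

\noindent{\it Step 2: Decay along a neck.}
Let $M(s)$ be the maximum of $n$ at the one or two points of $N_p$ where $\log|U|=s$. If $f=0$ on the part $s_1\le\log|U|\le s_2$ of the neck, then
\beq\label{neck}
M(s)\lesssim M(s_1)e^{-\lambda(s-s_1)}+M(s_2)e^{-\lambda(s_2-s)},
\eeq
where $\lambda=1-\nu_p/2$ at a stationary point, and $\lambda>1$ at an end.

Indeed, $|\phi|''\ge(\alpha^2+\Re V)|\phi|$ in the sense of distributions. At a stationary point, set $\rho=e^x$ and $|\phi|=\rho^{1/2}N(x)$. By (\ref{Vneck}),
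$$
N''\ge\bigl((m-\tfrac12)^2-\varsigma\bigr)N,\qquad\varsigma=C(\rho+\eps\rho^{-m}),\qquad\int\varsigma\,dx\lesssim\delta^{1/m}+K^{-1}.
$$
Lemma \ref{compare} applies, and $N\approx n$, $s=mx+O(1)$. At an end, $|\phi|''\ge(\beta^2+\alpha_1^2/2)|\phi|$ and $|ds/dy|$ is close to $\beta$, so the same lemma gives some $\lambda>1$.

Suppose now that $n\le M_*$ on $N_p$, and let $t_0\le\delta$. We claim:
\begin{itemize}
\item[(I)] if $f=0$ on $N_p\cap\{\mu\le t_0\}$, then $n\lesssim M_*(\mu/t_0)^\lambda$ on $N_p$;
\item[(O)] if ${\rm supp}\,f\subset N_p\cap\{\mu\le t_0\}$, then $n\lesssim M_*(t_0/\mu)^\lambda$ on $N_p$, and $n\lesssim M_*t_0^\lambda$ elsewhere.
\end{itemize}
For (I), let $s_2=\log(t_0/2)$ and $\log(K\eps)\le s\le s_2-L-1$. Choose $\xi$ equal to $1$ on $N_p\cap\{\log|U|\le s+L\}$ and supported in $N_p\cap\{\log|U|\le s+L+1\}$. By (\ref{cut}), and (\ref{neck}) on $[s,s_2]$,
$$
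M(s)\lesssim\|\xi\phi\|_E\lesssim e^{-\lambda L}M(s)+e^{-\lambda(s_2-s-L)}M_*,
$$
with constants independent of $L$. For a large fixed $L$ the first term is absorbed. The choice $s=\log(K\eps)$ also bounds $n$ on $N_p\cap\{|U|\le K\eps\}$. At the remaining points $\mu\gtrsim t_0$, and there is nothing to prove.

The proof of (O) is the same. The cutoff now vanishes on $N_p\cap\{\log|U|\le s-L-1\}$ and equals $1$ outside $N_p\cap\{\log|U|\le s-L\}$. The choice $s=\log\delta$ gives the bound outside $N_p$.

\medskip

\noindent{\it Step 3: Conclusion.}
If $y,z\in N_p$, we apply (I) or (O) with $M_*\approx1$ and $t_0\approx\mu(z)$. This bounds $n(y)$ by the $\lambda$-th power of the smaller of the two ratios of $\mu(y)$ and $\mu(z)$. If $z\in N_p$ and $y\in\mathcal R$, (O) gives $n(y)\lesssim\mu(z)^\lambda$. At an end $\lambda>1$, and interpolation with (\ref{base}) replaces $\lambda$ by $1$ and supplies the factor $e^{-\eta|y-z|}$. If $y,z\in\mathcal R$, we use (\ref{base}).

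Finally let $y\in N_p$ and $z\notin N_p$. Near the edge of $N_p$ we have just shown that $n\lesssim\mu(z)^{1-\nu(z)/2}e^{-\eta|z|}$. By (\ref{cut}) this holds on all of $N_p$, and (I) with $t_0\approx1$ adds the factor $\mu(y)^\lambda$. Multiplying these bounds by $\ell(y)^{1/2}$ gives $\ell(z)^{1/2}\Gamma(y,z)$ in each case.
\end{proof}

Near a stationary point, each dyadic range of $\mu$ has bounded measure for $dz/\ell$. At an end, $\int\Theta\,dz$ is bounded. Summing geometric series, we obtain $\mathcal G1_{\mathcal R}\lesssim\mu$ and
\beq\label{map}
\mathcal G(1_{N_p}\mu^s)\lesssim\begin{cases}
\mu&\hbox{if }s>1,\\
1_{N_p}\mu^s+\mu&\hbox{if }\nu_p-1<s<1,\\
\eps^{s+1-\nu_p}\,(1_{N_p}\mu^{\nu_p-1}+\mu)&\hbox{if }s<\nu_p-1.
\end{cases}
\eeq
At an end, the second line also holds for $s=\pm1$. In particular $\mathcal G1\lesssim1$.

\subsection{Explicit local solutions}\label{explicit}

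From here on $\|\omega_0\|\le1$. The wavenumber enters only through boundedly many factors $\alpha^2$, which we do not display. We drop the index $p$ from the exponents, and we place the stationary point under study at $0$.

\medskip

\noindent{\it Type (a).} Let $h=A+By+\alpha^2Ay^2/2$, where $A$ and $B$ are chosen so that $\omega_0+U''h=O(|y|^m)$. This is possible since $\omega_0=O(|y|^{m-2})$. Then
$$
\omega_0-Ray(h)=\omega_0+U''h-(U-c)(h''-\alpha^2h),\qquad h''-\alpha^2h=O(|y|).
$$
If $m=2$ we also use
\beq\label{g2}
g=(U-c)\log(U-c)-c,\qquad Ray(g)=(UU')'-\alpha^2(U-c)g.
\eeq
As $(UU')'\sim\frac32U''(0)^2y^2$, there is $a_p$ with $\omega_0+U''h-a_p(UU')'=O(|y|^3)$.

\medskip

\noindent{\it Type (b).} Write $U=\pm x^m$, where $x=x(y)$ is a smooth coordinate, and set
\beq\label{gb}
g=-(U-c)\int_{|x|}^\infty\frac{s^{j+1}\,ds}{(\pm s^m-c)^2}.
\eeq
Since $j+1$ is odd and $m$ is even, $(g/(U-c))'=x^{j+1}x'/(U-c)^2$ on both sides of $0$. Hence
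$$
Ray(g)=(x^{j+1}x')'-\alpha^2(U-c)g,
$$
and we choose $a_p$ with $\omega_0-a_p(x^{j+1}x')'=O(|y|^{j+1})$.

The function (\ref{gb}) is homogeneous of degree $j+2-m$ in $(x,c^{1/m})$, and the integrand is rational with double poles. On the compact set $\{|x|^m+|c|=1,\ \Im c\ge0\}$, $g$ is therefore locally of the form $g_1+g_2(U-c)\log(U-c)$, with $g_1,g_2$ holomorphic in $(x,c)$. By homogeneity, on each $B_y$,
\beq\label{gform}
g=\mu(y)^{\gamma-1}(g_1+g_2\,u\log u),
\eeq
where $g_1,g_2$ are bounded with all their derivatives in the rescaled variable and in $c/\mu(y)$. The function (\ref{g2}) has the same form, up to a factor $|\log\mu|$ in the bounds on $g_1$. For it, $\partial_c^3g=(U-c)^{-2}$, and $g=-U$ at $c=U$. In both cases, therefore,
\beq\label{gbound}
\ell^k|\partial_y^k\partial_c^3g|\lesssim\mu^{\gamma-4}q^{2+k}\quad(k=0,1),\qquad|g(y,U(y))|\lesssim|U|^{\gamma-1}.
\eeq

We set $h_p=0$ or $g_p=0$ when they have not been defined. With fixed cutoffs $\xi_p$, supported in $N_p$ and equal to $1$ near $p$, we write
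\beq\label{split}
\Phi=\sum_{p\in\mathcal S}\xi_p(h_p+a_pg_p)+\Psi,\qquad Ray(\Psi)=F.
\eeq

\subsection{Derivatives with respect to $c$}\label{deriv}

We freeze $\eps$, $\mu$ and $\ell$ at a given value of $c$, where all derivatives are evaluated. Let $\chi(y)$ be the following cutoff. Near each zero of $U$ in $\mathcal R$, it is a fixed function, equal to $1$ close to that zero and supported where $U'\ne0$. On $N_p$ it is $\chi_0(|U|/\eps)$, where $\chi_0=1$ on $[1/2,2]$ and $\chi_0$ is supported in $[1/4,4]$. Elsewhere $\chi=0$. We define
$$
X=\frac{\chi}{U'}\,\partial_y,\qquad Z=\partial_c+X.
$$
We say that $a\in S(w)$ if $|\partial_y^k\partial_c^na|\lesssim w\,\ell^{-k}\mu^{-n}$ for all $k,n$. We have $\ell|U'|\approx\mu$ on ${\rm supp}\,\chi$, and $q\approx1$ where $\chi\ne1$. Hence
\beq\label{Z}
\frac{\chi}{U'}\in S(\ell/\mu),\qquad\frac{Z(U-c)}{U-c}=\frac{\chi-1}{U-c}\in S(1/\mu).
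\eeq
Thus $Z$ costs a factor $1/\mu$ and does not worsen the singularity at $U=c$.

Let $\kappa=\theta+\nu$, except that $\kappa=5/2$ at points of type (a) with $m=2$. The source in (\ref{split}) satisfies
\beq\label{F}
\begin{aligned}
\|Z^nF\|_y&\lesssim\ell^{-2}\mu^{\kappa-n}&&(n\le3),\\
|(\ell\partial_y)^kZ^nF|&\lesssim\ell^{-2}\mu^{\kappa-n}q^k&&(k+n\le2).
\end{aligned}
\eeq
Indeed, at a stationary point $\ell^{-2}\mu^\kappa$ equals $\ell^3$ for type (a) with $m=2$, $\ell^m$ for type (a) with $m\ge3$, $\ell^{j+1}$ for type (b), and $\ell^j$ for type (c). These are the orders of vanishing of the corrected data. The term $(U-c)(h''-\alpha^2h)$ is in $S(\mu\ell)$. The term $(U-c)g$ has size at most $\mu^\gamma|\log\mu|$ and is handled by (\ref{gform}) and (\ref{Z}). The terms due to the $\xi_p$ are smooth and supported where $\mu\approx1$. At an end, (\ref{F}) follows from (d).

We introduce the weights
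$$
A_0=1,\quad A_1=\eps^{\sigma/2-1},\quad A_2=\eps^{\sigma-2},\quad A_3=\eps^{\sigma-3},
$$
$$
W_N=w_N+A_N\mu,\qquad w_N=\mu^{\nu-1}\max(\mu^{\theta-N},\eps^{\theta-N})\ \hbox{ on }N_p,\qquad w_N=0\ \hbox{ on }\mathcal R.
$$
We also set $Q_0=1$, $Q_1=\log(2+q)$, and $Q_k=q^{k-1}$ for $k\ge2$.

\begin{proposition}\label{regular}
For $N\le3$ and $k+N\le4$, the function $\Psi_N=Z^N\Psi$ satisfies
\beq\label{reg}
\|\Psi_N\|_y\lesssim W_N,\qquad|(\ell\partial_y)^k\Psi_N|\lesssim W_NQ_k.
\eeq
\end{proposition}

\begin{proof}
{\it Step 1: The weights.} For $1\le N\le3$ we claim that
\beq\label{W}
\mu^{-1}W_{N-1}\lesssim W_N,\qquad\mathcal G(\mu^{-1}W_{N-1})\lesssim W_N.
\eeq
We have $\mu^{-1}W_{N-1}=\mu^{-1}w_{N-1}+A_{N-1}$ and $\mu^{-1}w_{N-1}\le w_N$. Since $\theta+\nu\le2$, we have $w_N\gtrsim\mu^{1-N}$ on $N_p$. There,
$$
A_0\lesssim w_1,\qquad A_1\le\mu^{-1}+A_2\mu,\qquad A_2\le A_3\mu,
$$
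while $A_{N-1}\le A_N$ on $\mathcal R$. So $A_{N-1}\lesssim W_N$, which proves the first bound. It also gives $\mathcal GA_{N-1}\lesssim W_N$.

Next, $\theta$ is not an integer at a stationary point. Hence (\ref{map}) applies and yields
$$
\mathcal G(1_{N_p}\mu^{-1}w_{N-1})\lesssim1_{N_p}w_N+\max(1,\eps^{\theta_p-N})\mu.
$$
This is $O(W_N)$ because $\theta_p\ge\sigma$.

\medskip

\noindent{\it Step 2: The equation.} By (\ref{Z}), the $i$-fold commutator of $Z$ with $\partial_y^2$ has the form $a\partial_y^2+a'\partial_y$, with $a\in S(\mu^{-i})$ and $a'\in S(\ell^{-1}\mu^{-i})$. Applying $Z^N$ to $P\Psi=F/(U-c)$, we get
\beq\label{eqN}
P\Psi_N=\sum_{n<N}\Bigl(a^1_n\Psi_n''+a^2_n\Psi_n'+\frac{a^3_n\Psi_n}{U-c}\Bigr)+\sum_{n\le N}\frac{a^4_nZ^nF}{U-c},
\eeq
where $a^1_n,a^4_n\in S(\mu^{n-N})$, $a^2_n\in S(\ell^{-1}\mu^{n-N})$ and $a^3_n\in S(\ell^{-2}\mu^{1+n-N})$. Since $\Im c>0$ and the data decay at the ends, $\Psi_N\in H^1(I)$.

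\medskip

\noindent{\it Step 3: Pointwise bounds.} Suppose that $\|\Psi_n\|_y\lesssim W_n$ for $n\le N$. Substituting successively for the $\Psi_n''$ in (\ref{eqN}), we obtain
$$
\Psi_N''=\frac{H_N}{U-c}+\sum_{n<N}\tilde a_n\Psi_n',\qquad\tilde a_n\in S(\ell^{-1}\mu^{n-N}).
$$
Here $H_N$ is a combination of the $\Psi_n$ and $Z^nF$ with $n\le N$, and $\|H_N\|_y\lesssim\ell^{-2}\mu W_N$ by (\ref{F}) and (\ref{W}). Integrating on $B_y$ with (\ref{log}), and fixing the constant of integration by the $L^2$ bound on $\Psi_N'$, we get the case $k=1$ of (\ref{reg}). The case $k=2$ is the equation itself. The cases $k=3,4$ follow by differentiating it and using (\ref{F}), since each derivative costs at most $q/\ell$.

\medskip

\noindent{\it Step 4: Induction.} For $N=0$, (\ref{L1}) gives $\|P\Psi\|_y^*\lesssim\mu^{\kappa-1}$. At a stationary point, either $\nu-1<\kappa-1<1$, or $\kappa-1=3/2$ and $w_0=\mu$. At an end, $-1<\kappa-1\le1$. Proposition \ref{green} and (\ref{map}) give $\|\Psi\|_y\lesssim W_0$.

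For $N\ge1$, by (\ref{L1}), (\ref{F}), (\ref{W}) and (\ref{eqN}),
$$
\|P\Psi_N\|_y^*\lesssim\mu^{-1}W_{N-1}.
$$
If $\Psi_N$ vanishes on $\partial I$, we conclude by Proposition \ref{green} and (\ref{W}). This is the case unless a boundary point $y_b$ is a simple zero of $U$, because otherwise $X=0$ near $\partial I$.

At such a point $q=1/\eps$, and $(Z-X)^N\Psi=\partial_c^N\Psi=0$. As $X$ and $Z$ commute, Step 3 gives
$$
|\Psi_N(y_b)|\lesssim A_{N-1}|\log\eps|+\sum_{k=2}^NA_{N-k}\,\eps^{1-k}\lesssim A_N.
$$
We subtract $\Psi_N(y_b)$ times a fixed cutoff near $y_b$. This adds a source of size $A_N$ supported in $\mathcal R$, whose contribution is $O(A_N\mu)$.
\end{proof}

\begin{proposition}\label{third}
On $N_p$, for $k=0,1$,
\beq\label{t1}
|\partial_y^k\partial_c^3\Phi|\lesssim\mu^{-k\nu}\bigl(\eps^{\theta-3}\mu^{\nu-1}+\mu^{\gamma-4}q^{2+k}\bigr)+\eps^{\sigma-3}.
\eeq
On $\mathcal R$,
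\beq\label{t2}
|\partial_c^3\Phi|\lesssim\eps^{\sigma-3}+q^{3-\sigma},\qquad|\partial_y\partial_c^3\Phi|\lesssim\eps^{-3}+q^3,
\eeq
and both quantities are $O(\eps^{\sigma-3})$ on $\mathcal R\setminus{\rm supp}\,\chi$.
\end{proposition}

\begin{proof}
The explicit terms of (\ref{split}) are bounded by (\ref{gbound}). Writing $\partial_c=Z-X$, we get from (\ref{reg})
$$
\ell^k|\partial_y^k\partial_c^3\Psi|\lesssim W_3Q_k+1_{{\rm supp}\,\chi}\sum_{i=1}^3\mu^{-i}W_{3-i}Q_{k+i}.
$$
Outside ${\rm supp}\,\chi$, $q\approx1$ and the right hand side is $O(W_3)$. On $N_p\cap{\rm supp}\,\chi$, we have $\mu\approx\eps$ and $W_n\lesssim\mu^{\gamma-1-n}$. This proves (\ref{t1}). On $\mathcal R$, $W_n=A_n$, and (\ref{t2}) follows from Young's inequality and $Q_1\lesssim q^\sigma$.
\end{proof}

\section{Asymptotic behavior of $\psi$}

We prove (\ref{m1}) and (\ref{m2}). For $|c|\ge R/2$, with $R$ large, a Neumann series gives $\|\Phi\|_{W^{1,\infty}}\lesssim|c|^{-1}$. By Cauchy's formula, $\|\partial_c^3\Phi\|_{W^{1,\infty}}\lesssim|c|^{-4}$ for $|c|\ge R$.

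We have $\partial_c^3\Phi=\int_0^\infty\tau^3e^{ic\tau}\psi\,d\tau$ for large $\Im c$. We invert this relation and move the line of integration below the poles, which Proposition \ref{strip} allows:
$$
\tau^3\psi^{decay}=\frac1{2\pi}\int_{\Im c=b_0/\tau}e^{-ic\tau}\,\partial_c^3\Phi\,dc.
$$
The exponential is bounded on this line. Therefore
\beq\label{L1c}
|\partial_y^k\psi^{decay}|\lesssim\tau^{-3}\int_{\Im c=b_0/\tau}|\partial_y^k\partial_c^3\Phi|\,|dc|.
\eeq
The part $|\Re c|\ge R$ contributes $O(\tau^{-3})$. We cover the rest by finitely many of the discs of Section 3, and we use
$$
\int_{\Im c=b_0/\tau}|c-a|^{-s}\,|dc|\lesssim\tau^{s-1}\qquad(a\in\rit,\ s>1).
$$

If $y$ is away from the special points, then $\mu\approx1$ for every disc. Proposition \ref{third} then gives $\tau^{-1-\sigma}$ for $k=0$ and $\tau^{-1}$ for $k=1$.

Let $y$ be close to a special point $p$. For the discs with centre $c_0\ne U(p)$, $y$ belongs to $\mathcal R\setminus{\rm supp}\,\chi$, and they contribute $O(\tau^{-1-\sigma})$. So does the last term of (\ref{t1}) for the disc centred at $U(p)=0$. On the line of integration,
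$$
d_p\lesssim\mu\lesssim d_p+|c-a|\qquad\hbox{for }a=0\hbox{ and for }a=U(y).
$$

Let $k=0$. The term $\mu^{\gamma-4}q^2\lesssim d_p^{\gamma-2}|U-c|^{-2}$ contributes $\tau^{-2}d_p^{\gamma-2}$. If $\theta<1$, the term $\eps^{\theta-3}\mu^{\nu-1}$ contributes $\tau^{-1-\theta}d_p^{\nu-1}$. If $\theta\ge1$, then $\theta+\nu=\gamma$, and this term is at most $\eps^{-2}\mu^{\gamma-2}$, which again contributes $\tau^{-2}d_p^{\gamma-2}$. This proves (\ref{m1}).

Let $k=1$ and $s=\gamma-1-\nu\in(-1,1]$. Since $\theta\ge s+1$, the first two terms of (\ref{t1}) are bounded by $\mu^s|c-a|^{-3}$, with $a=0$ and $a=U(y)$ respectively. Their integrals are $O(\tau^2d_p^s)$ if $s\le0$. They are $O(\tau^2d_p^s+\tau^{2-s})=O(\tau^2d_p^s)$ if $s>0$. This proves (\ref{m2}).

\section{Behavior of the vorticity}

By (\ref{vort}),
\beq\label{duhamel}
e^{iU\tau}\omega^{decay}(\tau)=\omega^{decay}(0)+iU''\int_0^\tau e^{iUs}\psi^{decay}(s)\,ds.
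\eeq
By (\ref{m1}), $U''\psi^{decay}$ is integrable in time at every $y$. (At a point of type (b) or (c), $U''$ or $\psi$ vanishes.) We define $\omega^\infty$ as the limit of (\ref{duhamel}). Then
$$
|\omega^{remain}(\tau)|\le|U''|\int_\tau^\infty|\psi^{decay}(s)|\,ds.
$$
Near $p$ we have $|U''|\lesssim|U-U(p)|^{1-2\nu}$. Inserting (\ref{m1}), we find $|U''\psi^{decay}(s)|\lesssim s^{-1-\sigma}$ for types (a) and (d), and away from the special points. For types (b) and (c) there are the additional terms $s^{-2}|y-p|^{j-m}+s^{-1-\theta}|y-p|^{-1}$. This gives (\ref{m4}).

Let $\Phi^{modes}$ be the transform of $\psi^{modes}$. It solves $Ray(\Phi^{modes})=\omega^{modes}(0)$ and is regular for real $c$. Taking $c=U(y)$ gives $\omega^{modes}(0)+U''\Phi^{modes}(y,U(y))=0$. Therefore
\beq\label{profile}
\omega^\infty(y)=\omega_0(y)+U''(y)\,\Phi(y,U(y)+i0).
\eeq
Away from the special points this is bounded, by (\ref{reg}). Near $p$, with $U(p)=0$, (\ref{split}) gives
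$$
\omega^\infty=(\omega_0+U''h_p)+U''(a_pg_p+\Psi)\big|_{c=U(y)+i0}.
$$
The first term is $O(|U|^{\gamma-2\nu})$ by construction. At $c=U(y)$ we have $\mu\approx|U|$ and $W_0\lesssim|U|^{\gamma-1}$. By (\ref{gbound}) and (\ref{reg}), the second term is $O(|U|^{1-2\nu}|U|^{\gamma-1})$. This proves (\ref{m3}) for $y\ne p$. At $y=p$ the second term vanishes: either $U''(p)=0$, or $p\in\partial I$, or $g_p$ and $\Psi$ tend to $0$ at $p$ as $c\to0$. Theorem \ref{main} is proved.

\section{Optimality of the estimates}

We prove Theorem \ref{sharp}. In (i)--(iii) we take $p=0$ and $U\sim by^m$.

\subsection{Decay near the stationary point}

In (i), the upper bounds follow from Theorem \ref{main}. In particular $|\psi|\lesssim\tau^{-\gamma}$ near $0$, with $\gamma=(j+2)/m<1$. By (\ref{duhamel}),
$$
|e^{iU\tau}\omega-\omega_0|\lesssim|y|^{m-2}\tau^{1-\gamma}.
$$
Let $\rho=\kappa_0\tau^{-1/m}$ and $J=[\rho,2\rho]$. On $J$, the right hand side is $O(\kappa_0^{m-2-j}\rho^j)$ and $U\tau=O(\kappa_0^m)$. For a small fixed $\kappa_0$ and large $\tau$, we thus have $|\omega/(ay^j)-1|\le1/2$ on $J$. Testing $\omega=\psi''-\alpha^2\psi$ against a nonnegative bump function adapted to $J$, we get
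$$
\rho^{j+1}\lesssim\rho^{-2}\|\psi\|_{L^1(J)},\qquad\rho^{j+1}\lesssim\rho^{-1}\|\psi'\|_{L^1(J)}+\rho^{j+3}.
$$
The three lower bounds follow by H\"older's inequality.

\subsection{Decay away from the stationary point}

Let $\Pi=(U-c)\Phi'-U'\Phi$ and $\Pi_0(c)=\Pi(0,c)$. Then
\beq\label{Pi}
\Pi'=\omega_0+\alpha^2(U-c)\Phi,\qquad\Bigl(\frac{\Phi}{U-c}\Bigr)'=\frac{\Pi}{(U-c)^2}.
\eeq
In (ii), the point is of type (c). Thus $\Phi=\Psi$ near $0$, and $|\Phi|\lesssim\ell^{j+2-m}$. Hence
$$
\Pi=\Pi_0+\frac{a\,y^{j+1}}{j+1}+O(\ell^{j+2}).
$$
Take $c=s\zeta$, with $s\to0^+$ and $\zeta$ in a compact subset of the upper half plane. The integral of $\Pi/(U-c)^2$ over a fixed small interval around $0$ is bounded, by (\ref{Pi}). After the scaling $y=s^{1/m}x$, this gives
$$
s^{-\theta}\Pi_0(s\zeta)\to-\frac{a\,I_{j+1}(\zeta)}{(j+1)I_0(\zeta)},\qquad I_n(\zeta)=\int_\rit\frac{x^n\,dx}{(bx^m-\zeta)^2},
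$$
provided that $I_0\ne0$.

For $b>0$ and $n\le m-2$, $I_n$ is a positive multiple of $\zeta^{(n+1)/m-2}$ times
$$
e^{-i\pi(n+1)/m}\bigl(1+(-1)^n\bigr)\quad(m\hbox{ even}),\qquad e^{-i\pi(n+1)/m}+(-1)^n\quad(m\hbox{ odd}).
$$
The case $b<0$ follows by conjugation. So $I_0\ne0$, and $I_{j+1}\ne0$ because $m$ or $j$ is odd. The limit is therefore a nonzero multiple of $\zeta^\theta$. As $\theta=\sigma\in(0,1)$, Cauchy's formula gives $|\partial_c^2\Pi_0(i\eps)|\approx\eps^{\sigma-2}$.

At $c=i\eps$ we have $q\approx1$ on $N_p$. By (\ref{reg}), $|\partial_c^2((U-c)\Phi)|\lesssim\mu W_2\lesssim\eps^{\sigma-2}$. For small fixed $\rho$, (\ref{Pi}) therefore yields
\beq\label{lowPi}
|\partial_c^2\Pi(y,i\eps)|\gtrsim\eps^{\sigma-2}\qquad\hbox{on }J=[\rho,2\rho].
\eeq
Suppose that $\|\psi\|_{L^\infty(J)}=o(\tau^{-1-\sigma})$. Then $\partial_c^n\Phi(\cdot,i\eps)=o(\eps^{\sigma-2})$ on $J$ for $n\le2$. Since (\ref{ray}) is regular on $J$, the same bound holds for the second derivatives in $y$, and by interpolation for the first ones. This contradicts (\ref{lowPi}) and proves (ii).

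\subsection{The order of depletion}

In (iii), the point is of type (a) with $h=0$. Thus $|\Phi|\lesssim\ell^2|\log\ell|$ and, by (\ref{Pi}),
$$
\Pi=\Pi_0+\frac{a\,y^{m+1}}{m+1}+o(\ell^{m+1}).
$$
The function (\ref{g2}) satisfies $g'(0)=0$, so $\Pi_0=-c\Psi'(0,c)$. Near $y=0$ we have $Z=\partial_c$ and $q\approx1$. Hence (\ref{reg}) gives $|\Pi_0|\lesssim|c|^{1+\nu}$ and $|\partial_c\Pi_0|\lesssim|c|^\nu$.

Any sequence $\rho\to0$ therefore has a subsequence along which $\rho^{-m-1}\Pi_0(\rho^m\zeta)$ converges locally uniformly on $\Im\zeta\ge0$. The limit $\Pi_\infty$ is continuous, and holomorphic for $\Im\zeta>0$. At $c=U(y)+i0$ we have $\Pi=-U'\Phi$. So (\ref{profile}) gives, locally uniformly in $x\ne0$,
\beq\label{limit}
\rho^{-m}\omega^\infty(\rho x)\to\frac{2a}{m+1}\,x^m-\frac{m-1}{x}\,\Pi_\infty(bx^m).
\eeq

Suppose that this limit vanishes for $0<|x|\le1$. Then $\Pi_\infty(bx^m)=Cx^{m+1}$ with $C\ne0$. For even $m$ this is impossible by parity. For odd $m$, $\Pi_\infty(\zeta)=C'|\zeta|^{1+1/m}$ for small real $\zeta$ of both signs. The values for $\zeta>0$ force $\Pi_\infty=C'\zeta^{1+1/m}$. Those for $\zeta<0$ then give $e^{i\pi(1+1/m)}=1$, which is false. Together with (\ref{m3}), this proves $\sup_{|y|\le\rho}|\omega^\infty|\approx\rho^m$.

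Suppose that $\|\psi\|_{L^\infty}=o(\tau^{-1-2/m})$, and take $\tau=\rho^{-m}$. Then $\omega^{remain}(\tau,\rho x)=o(\rho^m)$ for bounded $x$. Moreover
$$
\rho^{-m}\omega(\tau,\rho x)=\rho^{-m-2}(\partial_x^2-\alpha^2\rho^2)\,\psi(\tau,\rho x)\to0
$$
in the sense of distributions. Since $e^{-iU(\rho x)\tau}\to e^{-ibx^m}$, the limit (\ref{limit}) vanishes, a contradiction.

Finally, choose a test function $\varphi$ with $\int\omega^\infty\varphi\ne0$, supported in an interval $J$ free of stationary points. The integral $\int e^{iU\tau}\omega\varphi$ has a nonzero limit. After integrations by parts, it is bounded both by $C\tau^2\|\psi\|_{L^\infty(J)}$ and by $C\tau\|\psi'\|_{L^\infty(J)}+o(1)$. This ends the proof of (iii).

\subsection{Necessity of the spectral assumption}

Let $\phi\ne0$ solve (\ref{emb}) with $c_0=0$. Let $\varphi\ge0$ be a nonzero test function supported where $U\phi\ne0$, and let $\omega_0=U\varphi\bar\phi$. If $\psi$ had the form excluded in (iv), $\Phi(\cdot,i\eps)$ would be bounded in $L^\infty$ as $\eps\to0$. It would then be bounded in $E$ by (\ref{en}), which does not use (A3). A weak limit $\Phi_0\in H^1_0$ vanishes at the stationary points of $\mathcal S$, and solves $P_{0+i0}\Phi_0=\varphi\bar\phi$ away from them.

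The bilinear form of $P_{0+i0}$ is symmetric. By Hardy's inequality and (\ref{log}), it is continuous on the functions of $H^1_0$ which vanish at these points, and those vanishing near these points are dense among them. Pairing with $\phi$ gives $\int\varphi|\phi|^2=0$, which is absurd. Theorem \ref{sharp} is proved.

\section{Embedded eigenvalues}

We prove Theorem \ref{embedded}. Near the real numbers which are not embedded eigenvalues, Section 3 applies unchanged. Let $c_0$ be an embedded eigenvalue, with eigenfunction $\phi_0$.

A solution of (\ref{emb}) which vanishes on one side of a simple zero of $U-c_0$ is $C^1$ there, and vanishes on the other side by Gronwall's lemma. Hence the decaying solutions form a line, and $\phi_0'(0)\ne0$. We extend $U$ and $\omega_0$ smoothly to $\tilde I=[-d,\infty)$, and $\phi_0$ as a solution. For small $d>0$, $U\ne c_0$ on $[-d,0]$ and $\phi_0(-d)\ne0$. So $c_0$ is not an embedded eigenvalue on $\tilde I$.

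For $c$ near $c_0$, let $\tilde\Phi\in H^1_0(\tilde I)$ solve (\ref{ray}). Let $\phi(y,c)$ be the decaying homogeneous solution with $\phi(-d,c)=1$, and normalize $\phi_0=\phi(\cdot,c_0)$. At this velocity $\mathcal S$ is empty and there is no boundary term. The induction of Section \ref{deriv} then works to any order with $W_N=1$, and gives
\beq\label{all}
|\partial_y^k\partial_c^N\tilde\Phi|+|\partial_y^k\partial_c^N\phi|\lesssim Q_{k+N}.
\eeq
In particular $\tilde\Phi(0,c)$ and $\phi(0,c)$ are smooth up to the real axis. On $I$,
$$
\Phi=\tilde\Phi-\frac{\tilde\Phi(0,c)}{\phi(0,c)}\,\phi(y,c).
$$

If $y$ stays away from $\{U=c_0\}$, then $q\lesssim1$ for $c$ close to $c_0$. By Taylor's formula, $\Phi$ is then the sum of a principal part at $c_0$, of order at most that of $c_0$, and of a function with bounded derivatives. The principal part is the transform of the announced modes. These solve (\ref{vort}) away from the layers, because $Ray(\Phi)$ has no pole. Sections 4 and 5 apply to $\Phi$ minus the principal parts.

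If $c_0$ is simple, then $\Phi$ minus its pole is the sum of $\tilde\Phi$, of a smooth function of $c$ times $\phi$, and of a constant times
$$
\phi^\flat=\frac{\phi(\cdot,c)-\phi_0}{c-c_0}.
$$
Only the last term is new. By (\ref{all}),
$$
|\partial_c^3\phi^\flat|\lesssim\int_0^1s^3\,|U-c_0-s(c-c_0)|^{-3}\,ds.
$$
The integral of this on $\Im c=b_0/\tau$ is $O(\tau^2)$, and (\ref{L1c}) gives $|\psi^{decay}|\lesssim\tau^{-1}$.

If $\phi_0\in H^2$, then $U''\phi_0$ vanishes on $\{U=c_0\}$, and (\ref{emb}) shows by induction that $\phi_0$ is smooth. In this case $\phi^\flat\in H^1_0(\tilde I)$ solves $Ray(\phi^\flat)=\phi_0''-\alpha^2\phi_0$, with a smooth source. It therefore satisfies (\ref{all}), and Sections 4 and 5 apply on all of $I$. \qed

\section{Appendix}

\begin{lemma}\label{compare}
Let $N\ge0$ be continuous on $[x_1,x_2]$ and satisfy $N''\ge(\Lambda^2-\varsigma)N$, where $\Lambda>0$, $\varsigma\ge0$ and $\int\varsigma\le\Lambda$. Then
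$$
N(x)\le2H(x),\qquad H(x)=N(x_1)e^{-\Lambda(x-x_1)}+N(x_2)e^{-\Lambda(x_2-x)}.
$$
\end{lemma}

\begin{proof}
Replacing $N(x_1)$ by a slightly larger number, we may assume $H>0$. The maximum principle for $\Lambda^2-\partial_x^2$ gives
$$
N(x)\le H(x)+\frac1{2\Lambda}\int_{x_1}^{x_2}e^{-\Lambda|x-x'|}\varsigma(x')N(x')\,dx'.
$$
Since $e^{-\Lambda|x-x'|}H(x')\le H(x)$, we get $\sup N/H\le1+\frac12\sup N/H$.
\end{proof}

\end{document}
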